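# Holes of consecutive lengths in graphs of large chromatic number

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that for all $\kappa$ and $\nu$, every graph with clique number at most $\kappa$ and sufficiently large chromatic number has holes of $\nu$ consecutive lengths. This confirms a conjecture of Scott and Seymour. It was previously known for triangle-free graphs, and for $\nu\le 2$.

## 1. Introduction

Graphs are finite and simple. A *hole* is an induced cycle of length at least four. Two vertex sets are *anticomplete* if they are disjoint and no edge joins them. We write $\chi(X)$ for the chromatic number of the subgraph induced on $X$.

### Previous results

Chudnovsky, Scott and Seymour [2] proved a conjecture of Gyárfás [5]: a graph with bounded clique number and sufficiently large chromatic number has a long hole. Under the same hypotheses, the following stronger conclusions are known.

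- There is a long odd hole (Chudnovsky, Scott, Seymour and Spirkl [3]).
- There are holes of every length modulo any fixed integer, and each can be chosen anticomplete to a set of large chromatic number (Scott and Seymour [7, 1.3 and 1.6]).
- There are long holes of two consecutive lengths [7, 1.9].

For triangle-free graphs, Scott and Seymour [6] obtained holes of any prescribed number of consecutive lengths. They conjectured that this holds for every bound on the clique number; see [6] and [7, 1.8]. In [7] they report that an omitted argument gives three consecutive lengths, and that they could go no further.

### New results

We prove the conjecture, in a stronger form.

**Theorem 1.** *For all integers $\kappa,\nu\ge1$ and $m\ge0$ there exists $c$ with the following property. Every graph $G$ with $\omega(G)\le\kappa$ and $\chi(G)>c$ contains $\nu$ holes of consecutive lengths, and a set of chromatic number more than $m$ that is anticomplete to all of them.*

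A set of positive integers has *bounded gaps* if, for some $\nu$, it meets every set of $\nu$ consecutive positive integers.

**Corollary 2.** *Let $\kappa\ge1$, and let $S_1,\dots,S_n$ be sets of positive integers with bounded gaps. Every graph with clique number at most $\kappa$ and sufficiently large chromatic number has $n$ pairwise anticomplete holes, the $i$th of which has length in $S_i$.*

Theorem 1 implies all the results listed above. The case $n=1$ of Corollary 2 is Conjecture 1.5 of [6] and Conjecture 12.4 of the survey [8].

We use one result without proof. Let $\chi^\rho(G)$ be the maximum chromatic number of a ball of radius $\rho$ in $G$. A class $\mathcal C$ closed under taking induced subgraphs is *$\rho$-controlled* if there is a nondecreasing function $\phi:\mathbb N\to\mathbb N$ with $\chi(G)\le\phi(\chi^\rho(G))$ for all $G\in\mathcal C$.

**Theorem 3** (Scott and Seymour [7, 1.10]). *Let $\rho\ge3$, let $\mathcal C$ be a $\rho$-controlled class, and let $\ell\ge8\rho^2+6\rho$. For all $\kappa,m\ge0$ there exists $c$ such that every $G\in\mathcal C$ with $\omega(G)\le\kappa$ and $\chi(G)>c$ has a hole of length exactly $\ell$ that is anticomplete to a set of chromatic number more than $m$.*

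The open case was therefore that of graphs whose balls have small chromatic number. We settle this case with an explicit bound.

**Theorem 4.** *Let $\tau,\nu\ge1$ and $m\ge0$ be integers. Let $G$ be a graph such that*

- **(L)** *$\chi^{3000}(G)\le\tau$, and*
- **(K)** *every induced subgraph $J$ with $\omega(J)<\omega(G)$ has $\chi(J)\le\tau$.*

*If $\chi(G)>16^\nu(m+\tau^2)$, then $G$ contains $\nu$ holes of consecutive lengths, and a set of chromatic number more than $m$ that is anticomplete to all of them.*

### Method

We look for induced paths of consecutive lengths between two terminals. The search alternates between two structures, called *wide frames* and *level frames*.

From a level frame we split off two paths whose lengths differ by one, leaving a wide frame (Lemma 7). A wide frame gives no control over distances from its terminals. The main new step, Lemma 5, restores this control: every wide frame contains a level frame *with the same two terminals*. So the process can be repeated as often as we like.

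Level frames are a relaxed form of the "showers" of [6], and we close paths into holes with a "recirculator" as in that paper. Lemma 6 is essentially from [3, Section 2], and the ordering to which we apply it is modelled on the proof of [3, 3.1]. The rerouting in Lemma 5 is in the spirit of the coarse Menger theorem for two paths [1, 4], although we do not use that theorem.

## 2. Frames

Throughout Sections 2–5, $G$ and $\tau$ satisfy (L) and (K), and
$$R=1000.$$

We write $d_H$ for the distance in $H$ between vertices or sets, and $N^r[X]$ for the set of vertices at distance at most $r$ from $X$. A set is *connected* if it is nonempty and induces a connected graph. We often identify a path or walk with its vertex set.

Distances do not decrease on passing to an induced subgraph. Hence, by (L), every ball of radius at most $3R$ in an induced subgraph of $G$ has chromatic number at most $\tau$.

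We also use the following standard fact. It holds because distinct distance layers of the same parity are anticomplete.

**Layering.** *If $H$ is connected, $a\in V(H)$ and $\emptyset\ne F\subseteq V(H)$, then there is a connected set $X\subseteq F$ with $\chi(X)\ge\chi(F)/2$ whose vertices all have the same distance from $a$ in $H$.*

A *frame* is a quadruple $(H,a,b,F)$, where $H$ is a connected induced subgraph of $G$, $a,b\in V(H)$, and $\emptyset\neq F\subseteq V(H)$.

- The frame is **wide** if $H$ has connected sets $A\ni a$ and $B\supseteq F\cup\{b\}$ such that
$$d_H(A,B)=R\qquad\text{and}\qquad d_H(w,A)=R\ \text{ for all }w\in F.$$
- The frame is **level** if $H$ has a connected set $B\supseteq F\cup\{b\}$ such that
$$d_H(a,w)\le d_H(a,B)+R-2\ \text{ for all }w\in F.$$

## 3. From a wide frame to a level frame

**Lemma 5.** *Let $(H,a,b,F)$ be a wide frame with $\chi(F)>2\tau$. Then there is a level frame $(H',a',b',F')$ such that $H'$ is an induced subgraph of $H$, $\{a',b'\}=\{a,b\}$, $F'\subseteq F$, and $\chi(F')\ge\chi(F)/4$.*

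**Proof.** Distances and neighbourhoods are taken in $H$ unless stated otherwise. Let $A,B$ witness that the frame is wide, and put $\lambda(x)=d(a,x)$. By layering, there are an integer $k$ and a connected set $X\subseteq F$ such that $\lambda=k$ on $X$ and $\chi(X)\ge\chi(F)/2>\tau$.

Define the *excess* of a walk of length $n$ from $x$ to $y$ to be
$$n-\bigl(\lambda(y)-\lambda(x)\bigr).$$
Each step contributes $0$, $1$ or $2$ to the excess, and a step that increases $\lambda$ contributes $0$.

**Step 1. There are paths from $a$ to $X$ and from $b$ to $X$ at distance at least $R/2=500$ from each other.**

Follow a path in $B$ from $b$ to $X$, and stop at its first vertex $y$ with $d(y,X)\le R$. Call the resulting path $I$. Let $J$ be a path of length at most $R$ from $y$ to some $w\in X$. Since $\chi(X)>\tau$, there is $w'\in X$ with $d(w,w')>3R$. Let $T$ be a path of length $R$ from $w'$ to $A$. Then:

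- Both ends of $J$ lie in $B$, so $I\cup J\subseteq N^{R/2}[B]$. Hence $d(I\cup J,A)\ge R/2$.
- We have $J\subseteq N^R[w]$ and $T\subseteq N^R[w']$, so $d(J,T)>R$.
- Every vertex of $I\setminus\{y\}$ has distance at least $R$ from both ends of $T$, and hence distance at least $R/2$ from $T$.

Thus the connected sets $A\cup T$ and $I\cup J$ contain the required paths.

**Step 2. Two rays that stay apart.**

For each $w\in X$ fix a shortest path $a=w_0,w_1,\dots,w_k=w$, called the *ray* of $w$. Thus $\lambda(w_j)=j$. For $w,w'\in X$, let $h(w,w')$ be the largest $j$ with $d(w_j,w'_j)\le10$. Choose $u,u'\in X$ so that $i=h(u,u')$ is minimum. Since $X$ has two vertices at distance more than $10$, we have $i<k$. Put
$$D=\{u_i,\dots,u_k\},\qquad D'=\{u'_i,\dots,u'_k\},\qquad z=u_i,$$
$$W=\{w_j:w\in X,\ i\le j\le k\},\qquad Z=N^{11}[W].$$
Let $K$ be a path of length at most $10$ from $u_i$ to $u'_i$. Note that $X\subseteq W$, that $K\subseteq N^5[W]$, and that $\lambda\ge i-11$ on $Z$.

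We have $d(u_j,u'_j)\ge11$ for $j>i$, and consequently $d(u_i,u'_i)\ge9$. So for $j,j'\ge i$,
$$9\le d(u_j,u'_j)\le d(u_j,u'_{j'})+|j-j'|\le2\,d(u_j,u'_{j'}).$$
Therefore
$$d(D,D')\ge5.\tag{1}$$
By the minimality of $i$,
$$\text{for every }w\in X,\text{ the set }\{w_i,\dots,w_k\}\text{ is within distance }10\text{ of each of }D,D'.\tag{2}$$

**Step 3. Routing one terminal to $z$.**

*There are connected sets $P,Q$, one containing $a$ and the other containing $b$, such that $z\in P$ and:*

- **(a)** *$d(P,Q)\ge50$, and $Q\cap Z$ consists of a single vertex $q$;*
- **(b)** *every vertex of $P\cap Z$ is joined to $z$ by a path in $P$ of length at most $120$;*
- **(c)** *$d(q,x)\ge\lambda(x)-i+50$ for every $x\in(P\cap Z)\cup K$.*

Stop each path from Step 1 at its first vertex in $Z$, and call the resulting paths $P_1$ and $Q$. Their distance is at least $500$, and each meets $Z$ only in its last vertex. We are free to exchange their names.

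*Case 1: $d(z,P_1\cup Q)\le120$.* We may assume that a path $J$ of length at most $120$ joins $z$ to a vertex $y\in P_1$. Let $P$ consist of $J$ and the initial segment of $P_1$ ending at $y$. Then $P\cap Z\subseteq J$, which gives (b). Every vertex of $J\cup K$ is within distance $130$ of $P_1$, and so has distance at least $370$ from $Q$. Also $\lambda\le i+120$ on $J\cup K$. This gives (a) and (c).

*Case 2: $d(z,P_1\cup Q)>120$.* Let $j\le i$ be largest with $d(u_j,P_1\cup Q)\le50$; it exists because $u_0=a$. Then $j<i-70$, and each of $u_j,\dots,u_i$ has distance at least $50$ from $P_1\cup Q$. We may assume that a path $J$ of length $50$ joins $u_j$ to a vertex $y\in P_1$. Let $P$ consist of $J$, the vertices $u_j,\dots,u_i$, and the initial segment of $P_1$ ending at $y$. Since $d(J,Q)\ge450$, (a) holds.

We have $\lambda<i-20$ on $J$, so $J$ misses $Z$. In particular $y\notin Z$, so the initial segment of $P_1$ also misses $Z$. Hence $P\cap Z\subseteq\{u_{i-11},\dots,u_i\}$. This gives (b), and together with (a) it gives (c) for $x\in P\cap Z$. Finally, if $x\in K$ then $d(q,x)>110$ and $\lambda(x)\le i+10$, so (c) holds for $x$ as well.

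**Step 4. Extending both sets to $X$.**

We define a walk $Q^+$ from $q$ to $X$. Follow a shortest path from $q$ to $W$, reaching some $w_j$ with $j\ge i$, and continue along $w_{j+1},\dots,w_k$. If this walk has distance at least $3$ from $D\cup D'$, let it be $Q^+$. Otherwise, stop at its first vertex within distance $2$ of $D\cup D'$, go to $D\cup D'$ by a path of length at most $2$, and follow $D$ or $D'$ to its end in $X$.

In either case $Q^+$ has the following properties.

- Its excess is at most $2\cdot11+2\cdot2=26$.
- All its vertices other than $q$ lie in $N^{10}[W]$, and those outside the initial shortest path lie in $N^2[W]$.
- By (1), some $D^*\in\{D,D'\}$ satisfies $d(Q^+,D^*)\ge3$.

Put
$$P^*=P\cup K\cup D^*,\qquad Q^*=Q\cup Q^+.$$
Both sets are connected and meet $X$. We claim that
$$d(P^*,Q^*)\ge3.\tag{3}$$

A vertex of $Q\setminus\{q\}$ has distance at least $50$ from $P$. It lies outside $Z$, so it has distance at least $7$ from $K\cup D^*$. It therefore remains to exclude a pair $x\in P\cup K$, $y\in Q^+$ with $d(x,y)\le2$.

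If $x\notin Z$, then $x\in P$ and $d(y,W)\ge10$. So $y$ lies on the initial shortest path of $Q^+$, and $d(q,x)\le13$. This contradicts (a).

If $x\in Z$, the bound on the excess of $Q^+$ gives
$$d(q,x)\le 2+26+\lambda(y)-\lambda(q)\le28+(\lambda(x)+2)-(i-11)=\lambda(x)-i+41.$$
This contradicts (c), and (3) follows.

**Step 5. The new frame.**

For $w\in X$, let $j$ be largest with $d(w_j,P^*\cup Q^*)\le10$. Since $D^*\subseteq P^*$, (2) shows that $j$ exists and $j\ge i$. Let $U_w$ be the walk that goes along $w_k,w_{k-1},\dots,w_j$ and then follows a shortest path from $w_j$ to $P^*\cup Q^*$. Thus $U_w\subseteq N^{10}[W]$.

The walk $U_w$ ends in one of $P^*,Q^*$, and it is anticomplete to the other. Indeed, $w_{j+1},\dots,w_k$ have distance more than $10$ from both sets. Each vertex of the final shortest path is at least as close to the set in which that path ends as to the other set. By (3), it has distance at least $2$ from the other set.

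Write $\{P^*,Q^*\}=\{Y,Y'\}$ in such a way that
$$F'=\{w\in X:U_w\text{ ends in }Y\}$$
has $\chi(F')\ge\chi(X)/2\ge\chi(F)/4$. Let $a'$ be the member of $\{a,b\}$ in $Y$, and let $b'$ be the member in $Y'$. Define
$$U=Y\cup\bigcup_{w\in F'}U_w,\qquad B'=Y'\cup X,\qquad H'=H[U\cup B'].$$
Then $H'$ is connected, $B'$ is a connected set containing $F'\cup\{b'\}$, and $U$ is anticomplete to $Y'$.

Let $p=z$ if $Y=P^*$, and let $p=q$ if $Y=Q^*$. Put
$$\Delta=d_{H'}(a',p)+k-\lambda(p).$$

*Upper bound.* Every $y\in Y\cap Z$ can be reached from $p$ by a walk in $Y$ of excess at most $240$:

- If $y\in P$, use (b).
- If $y\in K\cup D^*$, use at most $10$ steps of $K$, followed if necessary by steps of $D^*$ that increase $\lambda$.
- If $Y=Q^*$, then $y\in Q^+$ by (a), and we use an initial segment of $Q^+$.

For $w\in F'$, the reverse of $U_w$ starts in $Y\cap Z$ and has excess at most $20$. Hence
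$$d_{H'}(a',w)\le\Delta+260\qquad\text{for all }w\in F'.\tag{4}$$

*Lower bound.* Take a shortest path in $H'$ from $a'$ to $B'$. Its first vertex, and all its vertices before the last, lie in $U$. So it avoids $Y'$ and ends in $X$.

Let $y$ be its first vertex in $Z$. Either $y=a'$ or $d(y,W)=11$. The sets $X$, $K$, $D^*$, $Q^+\setminus\{q\}$ and all the $U_w$ lie in $N^{10}[W]$. So in both cases $y\in P\cap Z$ if $Y=P^*$, and $y=q$ if $Y=Q^*$. By (b), $d_{H'}(y,p)\le120$, and therefore $\lambda(y)\le\lambda(p)+120$. It follows that
$$d_{H'}(a',B')\ge d_{H'}(a',y)+k-\lambda(y)\ge\Delta-240.\tag{5}$$

By (4) and (5), $d_{H'}(a',w)\le d_{H'}(a',B')+500$ for all $w\in F'$. Since $500\le R-2$, the frame $(H',a',b',F')$ is level. ∎

## 4. Splitting off two paths

The next lemma is a version of [3, 2.2 and 2.4]. We include a proof.

**Lemma 6.** *Let $c\ge0$ and let $C\subseteq V(G)$ with $\chi(C)>c+3\tau^2$. Let $y_1,\dots,y_n$ be vertices outside $C$ such that every $v\in C$ is adjacent to at least one of them. Let $g(v)$ be the least index of such a neighbour. Then there are adjacent vertices $u,v\in C$ and a connected set $X\subseteq C$ such that:*

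1. *$y_{g(u)}$ is not adjacent to $v$;*
2. *$g(x)>\max\{g(u),g(v)\}$ for all $x\in X$;*
3. *$v$ has a neighbour in $X$, and $u$ has none;*
4. *$\chi(X)>c$.*

**Proof.** Call $v\in C$ *active* if it has a neighbour in a connected set $X_v\subseteq C$ with $\chi(X_v)>c+\tau$ and with $g>g(v)$ on $X_v$.

The inactive vertices have chromatic number at most $c+2\tau$. Otherwise they contain a connected set $D$ with $\chi(D)>c+2\tau$. Let $D_0$ be the set of vertices of $D$ on which $g$ is minimum. They have a common neighbour, so $\chi(D_0)\le\tau$. Some component of $D\setminus D_0$ then has chromatic number more than $c+\tau$. A vertex of $D_0$ with a neighbour in that component is active, a contradiction.

Hence the active vertices have chromatic number more than $\tau^2$. Define a graph $\Gamma$ on them: its edges are the edges $uv$ of $G$ such that $y_{g(u)}$ is nonadjacent to $v$ and $y_{g(v)}$ is nonadjacent to $u$.

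We claim that $\chi(\Gamma)>\tau$. Otherwise some stable set of $\Gamma$ has chromatic number more than $\tau$ in $G$. By (K), it contains a clique $Q$ of $G$ of size $\omega(G)$. Choose $v\in Q$ with $g(v)$ maximum. The vertex $y_{g(v)}$ has a non-neighbour $u\in Q$. Then $g(u)\neq g(v)$, so $g(u)<g(v)$, and thus $y_{g(u)}$ is nonadjacent to $v$. So $uv\in E(\Gamma)$, a contradiction.

Let $Y$ be the vertex set of a component of $\Gamma$ with chromatic number more than $\tau$. Then also $\chi(G[Y])>\tau$. Choose $v_0\in Y$ with $g(v_0)$ maximum. Delete the neighbours of $v_0$ from $X_{v_0}$, and let $X_1$ be a component of the remainder with $\chi(X_1)>c$.

If some vertex of $Y$ has a neighbour in $X_1$, put $X=X_1$. Otherwise put $X=X_1\cup\{x\}$, where $x\in X_{v_0}$ is adjacent to $v_0$ and has a neighbour in $X_1$. In the latter case, $x$ is not adjacent to all of $Y$, by (L).

In both cases, some but not all vertices of $Y$ have a neighbour in $X$. So there is an edge $uv$ of $\Gamma[Y]$ such that $v$ has a neighbour in $X$ and $u$ does not. All four conclusions hold. ∎

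**Lemma 7.** *Let $c\ge0$, and let $(H,a,b,F)$ be a level frame with $\chi(F)>4(c+5\tau^2)$. Then there are a wide frame $(H',b,v,F')$ and induced paths $P_0,P_1$ of $H$ from $a$ to $v$ such that:*

- *$H'$ is an induced subgraph of $H$, $F'\subseteq F$, and $\chi(F')>c$;*
- *$P_1$ has exactly one more edge than $P_0$;*
- *$(P_0\cup P_1)\setminus\{v\}$ is anticomplete to $V(H')\setminus\{v\}$.*

**Proof.** Write $d=d_H$ and $\lambda(x)=d(a,x)$, and let $B$ witness that the frame is level. By layering, there are $k$ and $F_0\subseteq F$ with $\lambda=k$ on $F_0$ and $\chi(F_0)\ge\chi(F)/2$. Since the frame is level, $\lambda\ge k-R+2$ on $B$.

Let $M$ be the component containing $B$ of the subgraph of $H$ induced on $\{x:\lambda(x)\ge k-R+2\}$. By layering in $M$ from $b$, there are $j$ and $C\subseteq F_0$ such that $d_M(b,w)=j$ for all $w\in C$ and
$$\chi(C)\ge\chi(F)/4>c+5\tau^2.$$
In particular $j,k>3R$, by (L).

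*An ordering.* List the vertices $x$ of $M$ with $d_M(b,x)\le j-R$ as $b_1=b,b_2,\dots,b_s$, in nondecreasing order of $d_M(b,x)$. Every nonempty initial segment of this list is connected. We claim that
$$d\bigl(w,\{b_1,\dots,b_s\}\bigr)=R\qquad\text{for all }w\in C.\tag{6}$$
The corresponding distance in $M$ is exactly $R$. Suppose that $H$ has a path of length at most $R-1$ from $w$ to some $b_i$. All its vertices before the last are within distance $R-2$ of $w$, so they satisfy $\lambda\ge k-R+2$. So does $b_i$. Hence the path lies in $M$, a contradiction. This proves (6).

For $w\in C$, let $\alpha(w)$ be the least $i$ with $d(w,b_i)=R$. By (L), each fibre of $\alpha$ has chromatic number at most $\tau$. For each vertex $y$ of $H$ with $\lambda(y)=k-1$ and with a neighbour in $C$, put
$$\beta(y)=\max\{\alpha(w):w\in C\text{ is adjacent to }y\}.$$
List these vertices as $y_1,\dots,y_n$, in **nonincreasing** order of $\beta$.

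*The construction.* Apply Lemma 6 to this list, with $c+2\tau$ in place of $c$. We obtain $u,v,X$ with $\chi(X)>c+2\tau$. Write $\bar u=y_{g(u)}$ and $\bar v=y_{g(v)}$, and let $t=\min\{\beta(\bar u),\beta(\bar v)\}$. By conclusion 2 of Lemma 6,
$$\alpha(x)\le\beta(y_{g(x)})\le t\qquad\text{for all }x\in X.$$
Consequently the set
$$F'=\{x\in X:\alpha(x)<t\text{ and }d(x,v)>3R\}$$
has $\chi(F')\ge\chi(X)-2\tau>c$. In particular $F'\neq\emptyset$, and so $t\ge2$.

Put $A'=\{b_1,\dots,b_{t-1}\}$ and $B'=X\cup\{v\}$. Both sets are connected. For each $x\in F'$ choose a path $T_x$ in $H$ of length $R$ from $x$ to $b_{\alpha(x)}\in A'$. Let
$$H'=H\Bigl[A'\cup B'\cup\bigcup_{x\in F'}T_x\Bigr].$$
By (6), the sets $A',B'$ witness that $(H',b,v,F')$ is a wide frame.

Let $P_0$ be a shortest path from $a$ to $\bar v$, followed by $v$. Let $P_1$ be a shortest path from $a$ to $\bar u$, followed by $u,v$. Their lengths are $k$ and $k+1$. Both are induced, since $\lambda(u)=\lambda(v)=k$ and $\bar u$ is not adjacent to $v$.

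*Anticompleteness.* Let $y\in(P_0\cup P_1)\setminus\{v\}$. We show that $y$ has distance at least $2$ from each of $X$, $A'$ and the paths $T_x$.

- **The set $X$.** For $y\in\{u,\bar u,\bar v\}$, use conclusions 2 and 3 of Lemma 6. Otherwise $\lambda(y)\le k-2$, whereas $\lambda=k$ on $X$.

- **The set $A'$.** If $y=u$, use (6). If $\lambda(y)\le k-R$, use the fact that $\lambda\ge k-R+2$ on $A'$. Otherwise $y$ is within distance $R-2$ of $\bar u$ or $\bar v$. Each of $\bar u,\bar v$ has a neighbour $w\in C$ with $\alpha(w)\ge t$, and such a vertex satisfies $d(w,A')\ge R+1$. Thus $\bar u$ and $\bar v$ have distance at least $R$ from $A'$, and $d(y,A')\ge2$.

- **The path $T_x$.** We have $\lambda\ge k-R+1$ on $T_x$, since its last vertex is in $M$ and the others are within distance $R-1$ of $x$. So we may assume that $\lambda(y)\ge k-R$. Then $d(y,v)\le R+1$, whereas $d(T_x,v)>2R$. Hence $d(y,T_x)\ge2$. ∎

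## 5. Proof of Theorem 4

Define $c_1=m+2\tau$ and $c_{n+1}=16(c_n+5\tau^2)$. Since $c_{n+1}+6\tau^2\le16(c_n+6\tau^2)$, we have
$$c_n+6\tau^2\le16^{n-1}(m+8\tau^2).\tag{7}$$

**Lemma 8.** *Let $n\ge1$, and let $(H,a,b,F)$ be a wide frame with $\chi(F)>c_n$. Then $H$ has $n$ induced paths between $a$ and $b$ with consecutive lengths, and some $F^*\subseteq F$ with $\chi(F^*)>m$ is anticomplete to all of them.*

**Proof.** We use induction on $n$.

For $n=1$, take a shortest path $P=p_0\dots p_r$ in $H$ from $a$ to $b$. For each $j$, the vertices of $N^1[P]$ at distance $j$ from $a$ are all within distance $2$ of $p_{\min(j,r)}$. By (L) and layering, $\chi(N^1[P])\le2\tau$. So we may take $F^*=F\setminus N^1[P]$.

Now let $\chi(F)>c_{n+1}$. Lemma 5 gives a level frame $(H',a',b',F')$ with $\{a',b'\}=\{a,b\}$ and $\chi(F')>4(c_n+5\tau^2)$. Lemma 7 then gives paths $P_0,P_1$ from $a'$ to a vertex $v$, and a wide frame $(H'',b',v,F'')$ with $\chi(F'')>c_n$.

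By induction, $H''$ has induced paths $Q_1,\dots,Q_n$ between $v$ and $b'$ with consecutive lengths, and some $F^*\subseteq F''$ with $\chi(F^*)>m$ is anticomplete to them. By the last conclusion of Lemma 7, each $P_i\cup Q_j$ is an induced path of $H$ between $a$ and $b$, and is anticomplete to $F^*$. These paths have $n+1$ consecutive lengths. ∎

**Proof of Theorem 4.** By (7),
$$\chi(G)>16^\nu(m+\tau^2)\ge2(c_\nu+\tau).$$
Work in a component of $G$ with maximum chromatic number. Fix a vertex $v_0$ in it, and put $\lambda(x)=d_G(v_0,x)$. By layering, there are $k$ and a connected set $C$ with $\lambda=k$ on $C$ and $\chi(C)>c_\nu+\tau$. By (L), $k>3R$.

Choose a shortest path $v_0,v_1,\dots,v_k$ with $v_k\in C$, and set
$$a=v_{k-R+1},\qquad b=v_{k-1},\qquad A_0=\{x:\lambda(x)\le k-R\},$$
$$A=A_0\cup\{a\},\qquad B=C\cup\{b\},\qquad F=\{w\in C:d_G(w,v_k)>3R\}.$$
The sets $A$ and $B$ are connected, and $\chi(F)>c_\nu$. For each $w\in F$ choose a path of length $R$ from $w$ to $A_0$, and let $T$ be the union of these paths. Put $H=G[A\cup B\cup T]$.

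Let $S$ be the induced path $v_{k-R+1}\dots v_{k-1}$ from $a$ to $b$. Since $d_G(T,v_k)>2R$, the set $T$ is anticomplete to $S$.

A shortest path in $H$ from $A$ to $B$ has nonempty interior, and this interior lies in $T$. So neither of its ends is $a$ or $b$. It therefore runs from $A_0$ to $C$, and has length at least $R$. It follows that $(H,a,b,F)$ is a wide frame. Apply Lemma 8 with $n=\nu$ to obtain $\nu$ paths and a set $F^*$.

On the interior of $S$ we have $k-R+2\le\lambda\le k-2$. So this interior is anticomplete to $A_0\cup C\cup T=V(H)\setminus\{a,b\}$. Adding $S$ to each of the $\nu$ paths therefore gives $\nu$ holes of consecutive lengths, all anticomplete to $F^*$. ∎

## 6. Proofs of Theorem 1 and Corollary 2

**Proof of Theorem 1.** Fix $\nu$ and $m$. Let $\mathcal C_\kappa$ be the class of graphs with clique number at most $\kappa$ that do not contain holes and a set as in the theorem. This class is closed under taking induced subgraphs. We prove by induction on $\kappa$ that its members have bounded chromatic number. The case $\kappa=1$ is trivial.

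Let $\kappa\geq2$, and let $\tau_0\ge1$ bound the chromatic number on $\mathcal C_{\kappa-1}$. Every $G\in\mathcal C_\kappa$ satisfies (L) and (K) with $\tau=\max\{\tau_0,\chi^{3000}(G)\}$. By Theorem 4,
$$\chi(G)\le16^\nu\Bigl(m+\max\{\tau_0,\chi^{3000}(G)\}^2\Bigr).$$
Thus $\mathcal C_\kappa$ is $\rho$-controlled for $\rho=3000$.

Put $\ell=8\rho^2+6\rho$ and $m_0=m$. For $i=1,\dots,\nu$, Theorem 3 gives a number $m_i$ with the following property: every member of $\mathcal C_\kappa$ with chromatic number more than $m_i$ has a hole of length $\ell+i$ that is anticomplete to a set of chromatic number more than $m_{i-1}$.

Suppose that $G\in\mathcal C_\kappa$ has $\chi(G)>m_\nu$. Apply this property for $i=\nu,\nu-1,\dots,1$, each time inside the set supplied by the previous application. We obtain holes of lengths $\ell+1,\dots,\ell+\nu$, and a set of chromatic number more than $m$ anticomplete to all of them. This contradicts $G\in\mathcal C_\kappa$. ∎

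**Proof of Corollary 2.** Use induction on $n$, the case $n=0$ being trivial. Let $m$ be such that chromatic number more than $m$ suffices for $S_1,\dots,S_{n-1}$. Choose $\nu$ so that $S_n$ meets every set of $\nu$ consecutive positive integers. Theorem 1 gives a hole with length in $S_n$ that is anticomplete to a set of chromatic number more than $m$. That set contains the other $n-1$ holes. ∎

## References

Statement numbers refer to the arXiv versions.

1. S. Albrechtsen, T. Huynh, R. W. Jacobs, P. Knappe and P. Wollan, A Menger-type theorem for two induced paths, *SIAM J. Discrete Math.* 38 (2024).
2. M. Chudnovsky, A. Scott and P. Seymour, Induced subgraphs of graphs with large chromatic number. III. Long holes, *Combinatorica* 37 (2017), 1057–1072.
3. M. Chudnovsky, A. Scott, P. Seymour and S. Spirkl, Induced subgraphs of graphs with large chromatic number. VIII. Long odd holes, *J. Combin. Theory Ser. B* 140 (2020), 84–97. arXiv:1701.07217.
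4. A. Georgakopoulos and P. Papasoglu, Graph minors and metric spaces, *Combinatorica* 45 (2025).
5. A. Gyárfás, Problems from the world surrounding perfect graphs, *Zastos. Mat.* 19 (1987), 413–441.
6. A. Scott and P. Seymour, Induced subgraphs of graphs with large chromatic number. IV. Consecutive holes, *J. Combin. Theory Ser. B* 132 (2018), 180–235. arXiv:1509.06563.
7. A. Scott and P. Seymour, Induced subgraphs of graphs with large chromatic number. X. Holes of specific residue, *Combinatorica* 39 (2019), 1105–1132. arXiv:1705.04609.
8. A. Scott and P. Seymour, A survey of $\chi$-boundedness, *J. Graph Theory* 95 (2020), 473–504. arXiv:1812.07500.
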